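\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\A{\mathbb A}
\newcommand\PP{\mathbb P}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\Gm{\mathbb G_m}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\newcommand\cI{\mathcal I}
\newcommand\cJ{\mathcal J}
\newcommand\fa{\mathfrak a}
\newcommand\fb{\mathfrak b}
\newcommand\fc{\mathfrak c}
\newcommand\kb{{\bar k}}
\DeclareMathOperator\Res{Res}
\DeclareMathOperator\Frac{Frac}
\DeclareMathOperator\dv{div}
\DeclareMathOperator\disc{disc}

\swapnumbers
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{satz}[defi]{Proposition}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{cor}[defi]{Corollary}

\title{Resolution of Singularities in Polynomial Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a projective variety of dimension $n$ and degree at most $d$ has a resolution of degree at most $d^{2^{O(n)}}$ which is an isomorphism over the smooth locus, provided the characteristic is zero or exceeds the same bound. In fixed dimension this is polynomial in $d$. As applications, we obtain polynomial values for the bounds on the characteristic in the theorems of Br\"unjes and Serp\'e on resolution and weak factorization.
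\end{abstract}

\maketitle

\section{Introduction}

Hironaka's theorem \cite{hir} provides a resolution of singularities for every variety of characteristic zero, but it does not say how large the resolution is. The question of size is tied to the question of the characteristics in which a construction survives, because characteristic $p$ is hardly felt as long as all degrees stay below $p$.

Model theory gives a qualitative answer. Eklof \cite{eklof} showed that for all $N$ and $d$ there is a $C$ such that subvarieties of $\PP^N$ of degree $d$ can be resolved in characteristic $p\geq C$. Br\"unjes and Serp\'e deduced this from their theory of enlarged schemes and proved the corresponding statement for weak factorization \cite[9.3, 9.10]{bs}. These arguments give no value for $C$.

Explicit bounds are due to Bierstone, Grigoriev, Milman and W\l odarczyk, who follow the canonical algorithm step by step. They bound its complexity and the characteristic in \cite{bgmw1}, and the degree of a log resolution in \cite{bgmw2}. On a smooth variety of dimension $m$, their complexity estimate lies in Grzegorczyk's class $\mathcal E^{m+3}$. For comparison, $\mathcal E^3$ already contains all towers of exponentials of fixed height.

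Our main result, Theorem \ref{main}, gives bounds which are \emph{polynomial} in the degree. There is an absolute constant $c$ such that, with
\[
  \Delta:=d^{\,2^{cn}},
\]
\emph{every projective variety of dimension $n$ and degree at most $d$ (where $d\geq2$), over any field of characteristic zero or greater than $\Delta$, has a resolution of degree at most $\Delta$ which is an isomorphism over the smooth locus.} The same holds for log resolutions of ideals generated in degree $d$. The dimension of the ambient space plays no role, and Hironaka's theorem is not used.

The starting point is Jung's method of projections and discriminants. In the forms given to it by Bogomolov and Pantev \cite{bp} and by Abramovich and de Jong \cite{adj}, it needs just one induction on the dimension, and \cite{adj} already observes that it works in large characteristic. Its drawback is that it modifies the smooth locus, in places that depend on the projections. We therefore give the projections indeterminate coefficients and blow up only the ideals generated by the \emph{coefficients} of the resulting polynomials. These ideals are trivial on the smooth locus. The main part of the paper proves that they still yield a toroidal variety.

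Several ingredients come from elsewhere. Projections with indeterminate coefficients are the basis of Zariski's equisingularity theory \cite{zar}. Lemma \ref{radius} is a valuative form of maximal contact. The use of a chain of nested balls was suggested by the stratifications of Mostowski \cite{mos} and Halupczok \cite{hal}. Unimodular triangulations of a simplicial cone by vectors of polynomial size were found by von Thaden \cite{vt}; we prove a version for complexes which also bounds a support function.

Concerning mere existence in positive characteristic, more has recently been announced. Perry and Schreieder \cite{ps} sketch a proof of resolution for $p$ large in terms of the dimension alone, and they report an anonymous formalized proof for all $p$. We use neither. To our knowledge the polynomial bound on the degree is new even over $\mathbb C$.

Unlike the resolutions of \cite{bgmw1,bgmw2}, ours is not obtained as a sequence of blow-ups with smooth centres, and we do not claim that it commutes with smooth morphisms. For weak factorization we bound the characteristic but not the length. We do not know whether the exponent $2^{cn}$ can be replaced by a polynomial in $n$.

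Section 2 fixes the notation. In section 3 we construct the polynomials whose coefficients will be blown up.

Section 4 collects properties of toric local rings, and section 5 uses them to make these polynomials monomial along a valuation.

In section 6 we obtain the toroidal model, and in section 7 we subdivide its cones.

Section 8 contains the resolution theorem, and section 9 the application to weak factorization.

\section{Basic definitions}

Let $k$ be a field with algebraic closure $\kb$. Let $p$ be its characteristic if that is positive, and $p:=\infty$ otherwise. Varieties are integral, but not necessarily geometrically integral.

Let $X\subseteq\PP^N_k$ be a closed subvariety of dimension $n\geq1$ and degree at most $d$, where $d\geq2$, and let $H$ be the hyperplane class. Let $Z_0\subsetneq X$ be a closed subset cut out by forms of degree $d$. Let $Z$ be the union of $Z_0$ and the non-smooth locus, and put $U:=X\setminus Z$. Pullbacks of divisors are denoted by the same letters.

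\begin{defi}
A quantity attached to these data is \emph{moderate} if its absolute value is at most $d^{2^{cn}}$ for an absolute constant $c$.
\end{defi}

Numbers of size $2^{n^{O(1)}}$ are moderate. So are sums of moderately many, and products of $n^{O(1)}$, quantities with a common moderate bound. \emph{We assume throughout that $p$ exceeds a sufficiently large moderate bound.}

\begin{lemma}\label{reduced}
A projective $k$-variety whose degree with respect to some ample line bundle is less than $p$ is geometrically reduced.
\end{lemma}

\begin{proof}
Let $p<\infty$. Over $\kb$ there are no embedded components, and the common multiplicity of the components is a power of $p$ which divides the degree.
\end{proof}

In particular $U$ is dense. A component of $X_\kb$ of degree $e$ spans a linear space of dimension less than $n+e$, so we may and will assume $n<N\leq(n+1)d$.

\begin{defi}\label{content}
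Let $K/k$ be purely transcendental, and let $P$ be a form on $\PP^N_K$. Write $P=\sum b_tQ_t$ with forms $Q_t$ over $k$ and elements $b_t\in K$ which are linearly independent over $k$. The $k$-span of the $Q_t$ depends only on $P$. We call it the \emph{content} of $P$.
\end{defi}

The $b_t$ stay independent over $\kb$. So a point $x\in X(\kb)$ is a common zero of the content if and only if $P(x)=0$.

\section{Generic projections}

Let $\ell_0,\ldots,\ell_N$ be linear forms with indeterminate coefficients. Let $h$ be a combination, with indeterminate coefficients, of a basis of the forms of degree $d$ vanishing on $Z_0$. Let $K_n$ be the field generated over $k$ by these indeterminates, and put $y_j:=\ell_j/\ell_0$.

The functions $z^{(n)}:=(y_1,\ldots,y_n)$ define a finite morphism from $X_{K_n}\setminus\{\ell_0=0\}$ to $\A^n$ of degree $\deg X$. For $n<l\leq N$, let $P_l(z^{(n)},y_l)$ be the characteristic polynomial of $y_l$ with respect to this morphism. It is monic in $y_l$ and has total degree $\deg X$. Put
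\[
  f_n:=\mathrm{Norm}(h/\ell_0^d)\cdot\prod_{l>n}\disc P_l\ \in K_n[z^{(n)}].
\]
Its degree is at most $B_n:=2Nd^2$. Put $B_{i-1}:=B_i^{12}$ and $B:=B_1$. Then $B$ is moderate, and $p>B$.

\begin{lemma}\label{top}
A point $x\in X(\kb)$ lies in $U$ if and only if $f_n(z^{(n)}(x))\neq0$. In particular $f_n\neq0$, and the $P_l$ are irreducible.
\end{lemma}

\begin{proof}
If $x\in Z_0$, the norm vanishes at $x$. Where $\disc P_{n+1}\neq0$, the hypersurface $P_{n+1}=0$ is \'etale over $\A^n$, and $X$ is finite and birational over it, hence smooth. So $f_n$ vanishes on $Z$.

Let $x\in U$. The fibre through $x$ is $X\cap\Pi$ for the generic linear space $\Pi$ of codimension $n$ through $x$, which is transversal to $X$ at $x$. For a component $X_1$ of $X_\kb$, the pairs $(x',\Pi')$ with $x'\in X_1\setminus\{x\}$ and $x,x'\in\Pi'$ form a variety of the same dimension as the variety of all $\Pi'$ through $x$. Its fibre over $\Pi$ has length at most $d<p$. So this fibre is \'etale, and its points map to the generic point of $X_1$. Thus $X\cap\Pi$ consists of $\deg X$ distinct geometric points of $U$, and they are algebraic over the coefficients of $\ell_0,\ldots,\ell_n$. Hence $h$ vanishes at none of them, and each $y_l$ with $l>n$ separates them.
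\end{proof}

\begin{defi}\label{tower}
For $i=n,\ldots,1$, suppose that we have a purely transcendental extension $K_i/k$, coordinates $z^{(i)}=(z^{(i)}_1,\ldots,z^{(i)}_i)$ and a nonzero $f_i\in K_i[z^{(i)}]$ of degree at most $B_i$. We put $z_i:=z^{(i)}_i$ and proceed as follows.

(a) For $0\leq s\leq B_i$ put
\[
  f_{i,s}:=\sum_{|\alpha|\leq s}\xi_{s,\alpha}\,\partial^\alpha f_i
\]
with new indeterminates $\xi_{s,\alpha}$. Let $\fc_{i,s}\subseteq\cO_X$ be the ideal generated by the content of the form $\ell_0^{B_i}f_{i,s}$. Dividing this content by $\ell_0^{B_i}$ gives a space $V_{i,s}$ of polynomials in $y_1,\ldots,y_N$.

(b) For each $l$ with $i<l\leq n$, adjoin new indeterminates $t=(t_1,\ldots,t_i)$. Let $\sigma$ be the field automorphism which replaces $\ell_a$ by $\ell_a+t_a\ell_0z_l$ for $1\leq a\leq i$ and fixes all other indeterminates. Put
\[
  f_{i,s,l}:=f_{i,s}^\sigma(z^{(i)}+tz_l),
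\]
where the superscript means that $\sigma$ is applied to the coefficients. As a function on $\PP^N$ this is $\sigma(f_{i,s})$, so it has the same content as $f_{i,s}$. Let $K_i'$ be the field obtained so far.

(c) Let $\cP_i$ be the following list of $K_i'$-subspaces of $K_i'[y_1,\ldots,y_N]$: the lines spanned by the $y_l$ and the $P_l$, and, for all $j\geq i$, the lines spanned by the $f_{j,s}$ and the $f_{j,s,l}$, and the spans of the $V_{j,s}$.

(d) For $1\leq\nu\leq i<l\leq N$, let $\delta_{\nu l}$ be the $k$-derivation which sends the coefficients of $\ell_\nu$ to those of $\ell_l$ and kills all other indeterminates. Consider a triple $(s,\nu,q)$, where $q\in K_i'[z^{(i)}]$ is an irreducible factor of $\varphi:=f_{i,s}$ which does not divide $\partial_\nu\varphi$. In the coordinates $(z^{(i)},y_{i+1},\ldots,y_N)$, define $\varepsilon:\A^i\dashrightarrow\A^N$ by
\[
  \varepsilon(\zeta):=\Bigl(\zeta,\ \bigl(-\varphi^{\delta_{\nu l}}(\zeta)/\partial_\nu\varphi(\zeta)\bigr)_{l>i}\Bigr).
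\]
For $V\in\cP_i$ and $0\leq e\leq B_i$, let $W$ be the span of the polynomials
\[
  (\partial_\nu\varphi)^{B_i-e}\cdot(\partial^\beta P)\circ\varepsilon\qquad(P\in V,\ |\beta|=e).
\]
They have degree at most $B_i(B_i-e)$. The graded subalgebra of $(K_i'[z^{(i)}]/(q))[T]$ generated by $WT$ has dimension at most $i$. By Noether normalization, it is finite over the algebra generated by at most $n$ elements $wT$ with $w\in W$ and $q\nmid w$. We choose such $w$ for every $V$ and $e$ and call them the \emph{test polynomials} of the triple.

(e) Adjoin new indeterminates $\eta_1,\ldots,\eta_{i-1}$ to get $K_{i-1}$, and put $z_a^{(i-1)}:=z_a^{(i)}-\eta_az_i$ for $a<i$. In the coordinates $(z^{(i-1)},z_i)$, each $q$ is, up to a constant, monic of degree $\deg q$ in $z_i$. Taking resultants with respect to $z_i$, put
\[
  f_{i-1}:=\prod_{(s,\nu,q)}\Bigl(\Res(q,\partial q/\partial z_i)\cdot\Res(q,\partial_\nu f_{i,s})\cdot\prod_w\Res(q,w)\Bigr),
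\]
where $w$ runs through the test polynomials of the triple.
\end{defi}

These resultants are nonzero, since $\deg q<p$. As $B_i\geq2N>2n$, the list $\cP_i$ has at most $B_i^4$ members, so a triple has at most $B_i^6$ test polynomials. The sum of $\deg q$ over all triples is at most $B_i^3$. Hence $\deg f_{i-1}\leq B_i^3(2B_i+B_i^8)\leq B_{i-1}$, and the recursion can continue. It ends with a nonzero constant $f_0$.

Note that $z_a^{(i)}-y_a$ is a linear combination of $y_{i+1},\ldots,y_n$ whose coefficients are polynomials in the $\eta$'s. Put $z_l:=y_l$ for $l>n$. Then $z_1,\ldots,z_N$ are linear coordinates on $\A^N$ over $K_0$, and $z_1,\ldots,z_i$ span the same space as $z^{(i)}$.

\begin{satz}\label{support}
All ideals $\fc_{i,s}$ are trivial on $U$, and the zero set of $\fc_{n,0}$ is $Z$.
\end{satz}

\begin{proof}
The second claim is \ref{top}. Let $x\in U(\kb)$, put $a:=z^{(i)}(x)$, and assume by descending induction that $f_i(a)\neq0$. Then $f_{i,s}(a)\neq0$, because the $\xi_{s,\alpha}$ are new indeterminates. So $q(a)\neq0$ for every triple.

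The direction $\eta:=(\eta_1,\ldots,\eta_{i-1},1)$ is generic over $K_i'$. So the line $a+T\eta$ misses the sets $\{q=w=0\}$ and $\{q=\partial_\nu f_{i,s}=0\}$, which have codimension at least two and do not contain $a$. By \ref{reduced}, $q$ is geometrically squarefree. The map $(T,\eta)\mapsto a+T\eta$ is an open immersion where $T\neq0$, and $T$ does not divide $q(a+T\eta)$, so $q(a+T\eta)$ is squarefree too. Having degree less than $p$, it is separable in $T$. Thus no factor of $f_{i-1}$ vanishes at $z^{(i-1)}(x)$.
\end{proof}

\section{Toric local rings}

Let $\Omega$ be an algebraically closed field with a non-archimedean absolute value and valuation ring $\cO$. Let $\kappa\subseteq\cO$ be an extension field of $k$ which maps isomorphically onto the residue field. Let $\Lambda$ be $\Z_{(p)}$ if $p<\infty$ and $\Q$ otherwise, and put $D:=B^{3n+1}$.

\begin{defi}
Let $m_1,\ldots,m_i\in\cO$ be algebraically independent over $\kappa$. Choose compatible roots, so that $m^\alpha$ is defined for $\alpha\in\Lambda^i$. Let $\Gamma\subseteq\Q^i$ be the cone generated by the $\alpha\in\Z^i\cap[-D,D]^i$ with $|m^\alpha|\leq1$. For a group $\Z^i\subseteq\Lambda'\subseteq\Lambda^i$ put
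\[
  A_{\Lambda'}:=\kappa[m^\alpha:\alpha\in\Gamma\cap\Lambda'],
\]
and let $R_{\Lambda'}$ be the henselization of $A_{\Lambda'}$ at the centre of $\cO$. We write $R=R(m_1,\ldots,m_i)$ for $R_{\Lambda^i}$. A \emph{monomial of $R$} is the product of a unit of $R$ and some $m^\alpha$ with $\alpha\in\Lambda^i$. It need not lie in $R$.
\end{defi}

Each $R_{\Lambda'}$ is a strictly henselian normal domain, algebraic over $A_{\Lambda'}$. Since $\cO$ is henselian, $R_{\Lambda'}$ is canonically a subring of $\cO$ dominated by $\cO$. We have $R(m_1,\ldots,m_{i-1})\subseteq R(m_1,\ldots,m_i)$.

\begin{satz}\label{chart}\mbox{}
\begin{enumerate}
\item If the product of two elements of $R$ is a monomial, both are monomials.
\item A monic polynomial over $R$ of degree less than $p$ whose discriminant is a monomial splits over $R$.
\item Let $\mu$ be a monomial with $|\mu|\leq1$. If $(m_1,\ldots,m_i,\mu)$ is a zero of a nonzero polynomial over $\kappa$ of degree at most $D$, then $\mu\in R$.
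\item Let $F'\subseteq\Frac R$ be a finite extension of $\kappa(m_1,\ldots,m_i)$. Then $R\cap F'$ is the localization, at the centre of $\cO$, of the integral closure of $A_{\Z^i}$ in $F'$. Its henselization is $R_{\Lambda'}$ for a lattice $\Lambda'$.
\end{enumerate}
\end{satz}

\begin{proof}
The ring $R$ is the union of the $R_{\Lambda'}$ for lattices $\Lambda'$, and these are strict henselizations of normal toric varieties. We use two known facts about such a ring. First, the units on the preimage of the torus are the products of units and characters \cite[11.6]{kato}. Second, a connected Galois \'etale cover of this preimage of degree prime to the characteristic becomes trivial after adjoining roots of characters, of order prime to the characteristic (the logarithmic Abhyankar lemma, \cite[4.7, 7.6]{ill}). The first fact gives (1). The second gives (2), because the Galois group permutes fewer than $p$ roots and $R$ is normal.

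(3) Put $\Gamma_0:=\Gamma\cap-\Gamma$. By the definition of $\Gamma$, we have $|m^\alpha|<1$ for $\alpha\in(\Gamma\setminus\Gamma_0)\cap\Lambda^i$. Choose a real vector $\lambda$ in the dual cone of $\Gamma$ which is orthogonal to no rational vector outside $\Gamma_0$. The monomial valuation $v$ with $v(m^\alpha)=\langle\alpha,\lambda\rangle$ is then nonnegative on the localization of $A_{\Lambda^i}$ at the centre of $\cO$. By faithful flatness, it extends to a valuation of $\Frac R$ which is nonnegative on $R$ and hence vanishes on units.

Write $\mu$ as a unit times $m^\alpha$, and the relation as $\sum Q_t(m)\mu^t=0$. Two nonzero terms have the same value under $v$. So there are $t\geq1$ and $\beta\in\Z^i\cap[-D,D]^i$ with $t\alpha-\beta\in\Gamma_0$. Then $\mu^t$ is a unit times $m^\beta$, and $|\mu|\leq1$ gives $\beta\in\Gamma$. Thus $\mu^t\in R$, and $\mu\in R$ by normality.

(4) Let $S$ be the localization in question. For some lattice $\Lambda''$ we have $R_{\Z^i}\subseteq S^h\subseteq R_{\Lambda''}$. The ring $R_{\Lambda''}$ is finite and generically Galois over $R_{\Z^i}$, with a subgroup of $\mathrm{Hom}(\Lambda''/\Z^i,\kappa^\times)$ as Galois group. Being normal, $S^h$ is the ring of invariants of a smaller subgroup, so it has the form $R_{\Lambda'}$. Finally $R$ is integral over $S^h$, whence $R\cap F'=S^h\cap F'=S$.
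\end{proof}

\begin{lemma}\label{hensel}
Let $Q\in R[T]$ have nonconstant reduction, and let $\tau\in\cO$ satisfy $Q(\tau)\in R$. If the reduction has degree one, or if $\tau\in\Frac R$, then $\tau\in R$.
\end{lemma}

\begin{proof}
By Hensel's lemma, $Q-Q(\tau)=Q_1Q_2$ in $R[T]$, where $Q_1$ is monic and $Q_2$ reduces to a nonzero constant. Then $Q_2(\tau)$ is a unit of $\cO$, so $Q_1(\tau)=0$. Both claims follow, since $R$ is normal.
\end{proof}

\section{Local uniformization}

Let $F$ be the function field of a component of $X_\kb$, equipped with a non-archimedean absolute value which is trivial on $\kb$ and has residue field $\kb$. Adjoin all indeterminates of section 3 to $F$, and extend the absolute value by \emph{Gauss's rule}: the value of a polynomial is the largest value of a coefficient. Extend it further to an algebraic closure $\Omega$, and let $\kappa$ be the algebraic closure of $K_0$ in $\Omega$. We are then in the situation of section 4.

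Gauss's rule also holds for any subset of the indeterminates, with coefficients depending on the others. It shows that the derivations $\delta_{\nu l}$, extended by zero on $F$, do not increase absolute values. By reduction to the residue field,
\begin{equation}\label{gauss}
  \Bigl|\sum b_tx_t\Bigr|=\max|x_t|
\end{equation}
for $x_t\in F$ and $k$-linearly independent $b_t\in K_0$. In particular $|y_l|=|z_l|=1$, and the automorphisms $\sigma$, extended by the identity on $F$, are isometries.

We use the same letters for coordinates and for their values in $\Omega$, so that $z=(z_1,\ldots,z_N)$ is a point of $\Omega^N$. For a polynomial $P$ over $\Omega$ of degree less than $p$ and for $r\in|\Omega^\times|$ put
\[
  M_e(P):=\max_{|\beta|=e}|\partial^\beta P(z)|,\qquad\|P\|_r:=\max_eM_e(P)r^e.
\]
These numbers do not depend on the choice of linear coordinates over $\kappa$, and $\|P\|_r$ is the maximum of $|P|$ on the closed ball of radius $r$ around $z$.

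\begin{lemma}\label{contentnorm}
If $r<1$ and $P$ lies in the $\kappa$-span of $V_{i,s}$, then $\|P\|_r\leq\|f_{i,s}\|_r$.
\end{lemma}

\begin{proof}
Represent the tautological $F$-point of $X$ by a vector $x\in F^{N+1}$ of norm one. On the ball of radius $r$ around $x$ we have $|\ell_0|=1$, and this ball maps onto the ball of radius $r$ around $z$. So for a form $Q$ of degree $B_i$,
\[
  \|Q/\ell_0^{B_i}\|_r=\max_\beta|\partial^\beta Q(x)|\,r^{|\beta|}.
\]
Now write $\ell_0^{B_i}f_{i,s}=\sum b_tQ_t$ as in \ref{content}, and apply \eqref{gauss} to each derivative.
\end{proof}

\begin{lemma}\label{transversal}
If $P$ is one of the polynomials $f_{l,s}$, $f_{j,s,l}$, $P_l$, then
\[
  \bigl|(\partial/\partial z_l)^eP(z)\bigr|=M_e(P)\quad\text{for all }e.
\]
Moreover $M_e(f_{j,s,l})=M_e(f_{j,s})$.
\end{lemma}

\begin{proof}
On polynomials in $z^{(l)}$, the operator $\partial/\partial z_l$ is the derivative in the direction $(\eta_1,\ldots,\eta_{l-1},1)$. These indeterminates occur neither in $f_{l,s}$ nor in $z^{(l)}$, so Gauss's rule settles the first case.

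In the second case,
\[
  (\partial/\partial z_l)^ef_{j,s,l}(z)=\sigma\bigl((t\cdot\nabla)^ef_{j,s}(z)\bigr)
\]
has absolute value $M_e(f_{j,s})$. All other derivatives of order $e$ are $\kappa$-linear combinations of the $\sigma(\partial^\beta f_{j,s}(z))$ with $|\beta|=e$, so they are no larger.

For $P_l$, temporarily adjoin indeterminates $t_1,\ldots,t_n$, and let $\sigma$ replace $\ell_a$ by $\ell_a-t_a\ell_l$ for $1\leq a\leq n$. Then $P_l^\sigma(z^{(n)}-ty_l,y_l)$ and $P_l$ are irreducible equations of the same hypersurface, hence proportional. So $\sigma\bigl((\partial/\partial z_l)^eP_l(z)\bigr)$ is a nonzero constant times $((t,1)\cdot\nabla)^eP_l(z)$, and Gauss's rule applies again.
\end{proof}

\begin{lemma}\label{radius}
For $1\leq i\leq n$ there is a radius $r_i\leq1$ with the following properties.
\begin{enumerate}
\item For all $s$ and all $r\leq r_i$ we have $\|f_{i,s}\|_r=|f_{i,s}(z)|$. If $r_i=1$, this value is $1$.
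\item If $r_i<1$, then some $\varphi=f_{i,s(i)}$ satisfies
\[
  M_0(\varphi)=M_1(\varphi)r_i>M_e(\varphi)r_i^e\quad\text{for all }e\geq2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The numbers $a_s:=\max_{e\leq s}M_e(f_i)$ are positive, nondecreasing, and equal to $1$ for $s\geq\deg f_i$. Put $r_i:=\min_sa_s/a_{s+1}$. By Gauss's rule,
\[
  M_e(f_{i,s})=\max_{e\leq e'\leq e+s}M_{e'}(f_i)\leq a_{s+e}\leq a_sr_i^{-e},
\]
with equality for $e=0$. This proves (1). If $r_i<1$, let $s=s(i)$ be the largest index with $a_s=r_ia_{s+1}$. Then both inequalities are equalities for $e=1$, and the second is strict for $e\geq2$.
\end{proof}

The next lemma approximates all coordinates of $z$ by algebraic functions of $z_1,\ldots,z_{i-1}$.

\begin{lemma}\label{centre}
Let $r_i<1$ and $\varphi:=f_{i,s(i)}$. There are a triple $(s(i),\nu,q)$ as in \ref{tower}(d) and a zero $\zeta=(z_1,\ldots,z_{i-1},c_i)$ of $q$ with $\partial_\nu\varphi(\zeta)\neq0$, such that
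\[
  o^i:=\varepsilon(\zeta)\qquad\text{and}\qquad u_i:=\varphi(z)/\partial_\nu\varphi(\zeta)
\]
satisfy $|z-o^i|\leq r_i=|u_i|$.
\end{lemma}

\begin{proof}
By \ref{transversal}, \ref{radius}(2) and the Newton polygon, $\varphi$ has a zero $\zeta$ of this form with $|z_i-c_i|=r_i$. In the coordinates $z^{(i)}$, choose $\nu$ with $|\partial_\nu\varphi(z)|=M_1(\varphi)$. Taylor's formula and \ref{radius}(2) give $|\partial_\nu\varphi(\zeta)|=M_1(\varphi)$, so $|u_i|=r_i$. Let $q$ be an irreducible factor of $\varphi$ vanishing at $\zeta$.

Let $l>i$ and $\delta:=\delta_{\nu l}$. This derivation sends $z^{(i)}_\nu$ to $y_l$ and kills the other $z^{(i)}_a$. Consider the polynomial $Q:=y_l\,\partial_\nu\varphi+\varphi^\delta$ in $z^{(i)}$, with $y_l\in\Omega$ regarded as a constant. Then $\partial^\beta Q(z)=\delta(\partial^\beta\varphi(z))$ for all $\beta$, so
\[
  |Q(\zeta)|\leq\|Q\|_{r_i}\leq\|\varphi\|_{r_i}=r_iM_1(\varphi).
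\]
Division by $\partial_\nu\varphi(\zeta)$ shows that the $y_l$-coordinates of $z$ and $o^i$ differ by at most $r_i$.
\end{proof}

\begin{defi}\label{active}
An index $j\leq n$ is \emph{active} if $r_j<\min(1,r_1,\ldots,r_{j-1})$. Let $1\leq i\leq n$. If no $j\leq i$ is active, then $r_i=1$, and we put $\varphi_i:=z_i$. Otherwise let $j\leq i$ be the largest active index, so that $r_j\leq r_i$, and put
\[
  \varphi_i:=f_{i,s(i)}\ \text{ if }j=i,\qquad\varphi_i:=f_{j,s(j),i}\ \text{ if }j<i.
\]
The polynomial $\varphi_i$ lies in $\kappa[z_1,\ldots,z_i]$ and involves $z_i$, by \ref{transversal}. So the elements $m_i:=\varphi_i(z)$ of $\cO$ are algebraically independent. We put $R_i:=R(m_1,\ldots,m_i)$ and $R_0:=\kappa$.
\end{defi}

\begin{lemma}\label{compare}
Let $j\leq i$ be active, and let $\mu$ be a monomial of $R_i$ with $|\mu|\leq1$. If $\mu$ is a quotient of two polynomials over $\kappa$ of degree at most $2B^2$ in $z_1,\ldots,z_i,c_j$, then $\mu\in R_i$.
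\end{lemma}

\begin{proof}
The point $(z_1,\ldots,z_i,c_j)$ is a generic point of a hypersurface of degree at most $B$. Its image under a rational map given by forms of degree at most $B^3$ is $(m_1,\ldots,m_i,\mu)$. By B\'ezout's theorem, this image lies on a hypersurface of degree at most $B\cdot B^{3i}\leq D$. Now apply \ref{chart}(3).
\end{proof}

\begin{thm}\label{local}
The ring $R_n$ contains $z_1,\ldots,z_N$. Every $f_{i,s}(z)$ is a monomial of $R_n$, and it divides $P(z)$ in $R_n$ for all $P\in V_{i,s}$.
\end{thm}

\begin{proof}
Write $o^j_l$ for the $z_l$-coordinate of $o^j$. We prove the following statements by induction on $i\leq n$. They are empty for $i=0$.
\begin{itemize}
\item[(A$_i$)] $z_1,\ldots,z_i\in R_i$, and the $f_{j,s}(z)$ with $j\leq i$ are monomials of $R_i$.
\item[(B$_i$)] Let $j\leq i$ be active. Then $u_j\in R_j$ and $o^j\in R_j^N$. For every $V\in\cP_j$ there is a monomial $\mu_{j,V}$ of $R_j$ with $|\mu_{j,V}|=\max_{P\in V}\|P\|_{r_j}$ and
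\[
  P(o^j+u_jT)\in\mu_{j,V}\,R_j[T_1,\ldots,T_N]\quad\text{for all }P\in V.
\]
It is a quotient of polynomials of degree at most $B^2$ in $z_1,\ldots,z_j,c_j$.
\item[(C$_i$)] $z_l-o^j_l\in u_jR_i$ for all active $j\leq i$ and all $l\leq i$.
\end{itemize}
If $V$ is spanned by $P$, we write $\mu_{j,P}$ for $\mu_{j,V}$.

If no $j\leq i$ is active, then $z_i=m_i\in R_i$, and the $f_{i,s}(z)$ are units by \ref{radius}(1). So assume that some $j\leq i$ is active.

\textbf{First} we prove (B$_i$). Only the case where $j=i$ is active is new; we use the notation of \ref{centre}. By (A$_{i-1}$), the element $f_{i-1}(z)$ is a monomial of $R_{i-1}$, and by \ref{chart}(1) so are all the resultants in \ref{tower}(e). Hence $q(z_1,\ldots,z_{i-1},T)$ splits over $R_{i-1}$ by \ref{chart}(2). Each resultant is, up to a constant, a product over the roots of $q$. So $\partial_\nu\varphi(\zeta)$ and the values $w(\zeta)$ of the test polynomials are monomials. In particular $u_i$ is a monomial of $R_i$, and $u_i\in R_i$ by \ref{compare}.

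Fix $V$ and $e$, and let $W$ be the corresponding space. If it has no test polynomial, then $W$ vanishes at $\zeta$. Otherwise let $w_e$ be a test polynomial for $W$ with $|w_e(\zeta)|$ maximal. By \ref{compare}, $w(\zeta)/w_e(\zeta)\in R_i$ for all test polynomials $w$ for $W$. For any $w'\in W$, the quotient $w'(\zeta)/w_e(\zeta)$ is integral over the $\kappa$-algebra generated by these, so it lies in $R_i$ too. Therefore the coefficients of degree $e$ of $P(o^i+u_iT)$, for $P\in V$, are multiples of the monomial
\[
  w_e(\zeta)\,m_i^e\big/\partial_\nu\varphi(\zeta)^{B_i},
\]
which is itself a $\kappa$-linear combination of such coefficients. Let $\mu_{i,V}$ be one of these monomials of largest absolute value. It divides the others by \ref{compare}, so it has the required properties. For $P=y_l$ it has absolute value one, so it lies in $R_i$, and we get $o^i\in R_i^N$.

\textbf{Second} we prove (C$_i$). For $l<i$ this follows from (C$_{i-1}$) and $o^i_l=z_l$. For an active $j\leq i$ put
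\[
  Q(T):=\varphi_i(z_1,\ldots,z_{i-1},o^j_i+u_jT)/\mu_{j,\varphi_i},\qquad\tau:=(z_i-o_i^j)/u_j.
\]
Then $Q\in R_i[T]$ by (B$_i$) and the case $l<i$. We have $\tau\in\cO$ by \ref{centre}, and $Q(\tau)=m_i/\mu_{j,\varphi_i}\in R_i$ by \ref{compare}. By \ref{transversal}, the coefficient of $T^e$ in $Q(\tau+T)$ has absolute value
\[
  M_e(\varphi_i)\,r_j^e\big/\|\varphi_i\|_{r_j}.
\]
Let $j\leq i$ be the largest active index. Then \ref{transversal} and \ref{radius}(2) show that the reduction of $Q$ has degree one. So $\tau\in R_i$ by \ref{hensel}, and in particular $z_i\in R_i$. For a smaller active index $j$ the radius is larger, so $M_1(\varphi_i)r_j>M_0(\varphi_i)$, and the reduction is not constant. We now know that $\tau\in\Frac R_i$, so \ref{hensel} applies again.

\textbf{Third} we complete (A$_i$). Let $j\leq i$ be the largest active index. By (B$_i$) and (C$_i$), the quotient $f_{i,s}(z)/\mu_{j,f_{i,s}}$ lies in $R_i$. It has absolute value one by \ref{radius}(1), so it is a unit. This finishes the induction.

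\textbf{Finally} let $l>n$. The discriminant of $P_l$ divides the monomial $f_n(z)$, so $z_l\in R_n$ by \ref{chart}. For active $j$, repeat the second step with
\[
  Q(T):=P_l(z_1,\ldots,z_n,o^j_l+u_jT)/\mu_{j,P_l},\qquad\tau:=(z_l-o^j_l)/u_j.
\]
Here $Q(\tau)=0$ and $M_0(P_l)=0$, so the reduction is not constant, and $\tau\in R_n$. Thus $z\in o^j+u_jR_n^N$ for every active $j$.

Now let $P\in V_{i,s}$. If no $j\leq i$ is active, then $f_{i,s}(z)$ is a unit and divides $P(z)$. Otherwise let $j\leq i$ be the largest active index. By (B$_n$), $P(z)$ is a multiple of $\mu_{j,V_{i,s}}$. By \ref{contentnorm} and \ref{compare}, this is a multiple of $\mu_{j,f_{i,s}}$, which is a unit times $f_{i,s}(z)$.
\end{proof}

\section{The toroidal model}

We use the language of \cite[Ch.~II]{kkms}. A toroidal embedding without self-intersection has a complex of cones $\sigma$ with lattices $N_\sigma$, one for each stratum. A Cartier divisor supported on the boundary defines a function on this complex which is linear on each cone. Its value at the primitive vector of a ray is its multiplicity along the corresponding component.

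\begin{defi}\label{model}
Consider all products $\fc_{i_1,s_1}^{e_1}\cdots\fc_{i_n,s_n}^{e_n}$ with $0\leq e_1,\ldots,e_n\leq D$. The number $g$ of ordered pairs $(\fa,\fb)$ of such ideals is moderate. Let $X'$ be the normalized blow-up of $X$ in the product of all $\fa+\fb$. Each $\fa+\fb$, in particular each $\fa$, defines a Cartier divisor on $X'$. We put
\[
  \Theta_{\fa,\fb}:=\dv\fa-\dv(\fa+\fb),\qquad L:=H+\sum_{(\fa,\fb)}\bigl(nBD\cdot H-\dv(\fa+\fb)\bigr).
\]
\end{defi}

By \ref{support}, the morphism $X'\to X$ is an isomorphism over $U$. The $\Theta_{\fa,\fb}$ are effective, and the support of their sum $\Theta$ is the preimage of $Z$.

\begin{lemma}\label{numerical}
The divisor $L$ is ample and globally generated, and all $L\pm\Theta_{\fa,\fb}$ are nef. The numbers $L\cdot H^{n-1}$, $L^n$ and $\Theta\cdot L^{n-1}$ are moderate. The components of $\Theta$ are geometrically reduced, and $X'$ is geometrically normal.
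\end{lemma}

\begin{proof}
Each $\fa+\fb$ is generated by forms of degree $nBD$. So the summands of $L$ are globally generated, and together they define a finite morphism to a product of projective spaces. Each $\Theta_{\fa,\fb}$ is a difference of two summands. This proves the first sentence.

For $b:=1+gnBD$, the class $bH-L$ is effective. As $H$ and $L$ are nef, we get $L^j\cdot H^{n-j}\leq b^jd$, and $\Theta\cdot L^{n-1}\leq gL^n$. By \ref{reduced}, the components of $\Theta$ have separable function fields. So $X'$ is smooth at their generic points, hence smooth in codimension one. Since $X'$ satisfies $(S_2)$, it is geometrically normal.
\end{proof}

\begin{thm}\label{toroidal}
$U_\kb\subseteq X'_\kb$ is a toroidal embedding without self-intersection. For every cone $\sigma$ of its complex, the functions $\Theta_{\fa,\fb}$ generate the dual cone of $\sigma$.
\end{thm}

\begin{proof}
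Let $x\in X'_\kb$ be a closed point, and let $F$ be the function field of its component. There is an absolute value on $F$ with centre $x$ and residue field $\kb$: take a smooth point over $x$ on the normalized blow-up of $x$, and a monomial valuation with $\Q$-independent weights there. We apply section 5 to it. Let $S$ be the local ring of $X'_\kappa$ at the unique point over $x$. It is normal and dominated by $\cO$, and its field of fractions is $F':=\kappa(z_1,\ldots,z_N)$.

By \eqref{gauss}, the invertible ideal $\fc_{j,s}S$ is generated by $f_{j,s}(z)$ and also by each $f_{j,s,l}(z)$, and the $z_i$ are units of $S$. So for $\alpha\in\Z^n\cap[-D,D]^n$, the numerator and the denominator of $m^\alpha$ generate ideals $\fa S$ and $\fb S$ as in \ref{model}. Since $(\fa+\fb)S$ is invertible, one of them divides the other. Hence $m^\alpha\in S$ if $|m^\alpha|\leq1$, and then $m^\alpha$ is a local equation of $\Theta_{\fa,\fb}$. By normality and \ref{chart}(4), $S$ dominates $S_0:=R_n\cap F'$.

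Conversely, by \ref{local}, the ring $S_0$ dominates a local ring of $X_\kappa$, and $\fc_{i,s}S_0$ is generated by $f_{i,s}(z)$. So $S$ is a local ring of the normalized blow-up of $\mathrm{Spec}\,S_0$ in the product of the $(\fa+\fb)S_0$.

The henselization of $S_0$ is that of a toric variety, by \ref{chart}(4). There each $f_{i,s}(z)$ is invertible on the torus, hence a unit times a character. So each $\fa+\fb$ is generated by two characters, and the normalized blow-up is \'etale locally toric. Its dual cone at our point is generated by $\Gamma$ and by those quotients of two such characters which lie in $\cO$, hence by local equations of divisors $\Theta_{\fa,\fb}$. The complement of the torus is $m_1\cdots m_n=0$. This is the preimage of $Z$, by \ref{support} and because $f_{n,0}(z)$ is a monomial.

The resulting \'etale chart at $x$ is defined over a finitely generated $\kb$-subalgebra of $\kappa$. Specializing to a general $\kb$-point gives such a chart over $\kb$. Finally, two local branches of the boundary at $x$ are distinguished by the multiplicity of some $\Theta_{\fa,\fb}$. So they belong to different global components, and there is no self-intersection.
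\end{proof}

\section{Subdividing cones}

Let $\Sigma$ be the complex of $X'_\kb$, and put $\|\lambda\|:=\Theta(\lambda)$ for a point $\lambda$ of $\Sigma$. The primitive vectors of the rays have moderate norm by \ref{numerical}. For each cone $\sigma$, a maximal independent subset of the $\Theta_{\fa,\fb}$ embeds $N_\sigma$ in $\Z^{\dim\sigma}$, and the coordinates of $\lambda\in\sigma$ lie between $0$ and $\|\lambda\|$. In particular, nonzero lattice vectors of $\sigma$ have norm at least one, and vectors of moderate norm have moderate determinants.

A group acting on $\Sigma$ is \emph{admissible} if it fixes all functions $\Theta_{\fa,\fb}$. An element which preserves a cone then fixes it pointwise. The group $\mathrm{Aut}(\kb/k)$ is admissible.

\begin{satz}\label{fan}
There are a unimodular subdivision of $\Sigma$ and a function $\psi\geq0$, integral and linear on its cones, with the following properties.
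\begin{enumerate}
\item On each cone of $\Sigma$, the function $\psi$ is concave, and its domains of linearity are cones of the subdivision.
\item $\|v\|$ and $\psi(v)$ are moderate for the primitive vector $v$ of every ray of the subdivision.
\end{enumerate}
Both can be chosen invariant under a given admissible group.
\end{satz}

\begin{proof}
We consider simplicial subdivisions with a marked lattice vector on each ray. The \emph{multiplicity} of a cone is the index of the span of its marked vectors in its lattice. A function $\psi$ which is linear on the cones has \emph{margin} $\delta$ if it stays concave on each cone of $\Sigma$ whenever its values at the marked vectors are changed by at most $\delta$. A positive margin implies (1). For adjacent maximal cones $\tau,\tau'$ inside a cone of $\Sigma$, the \emph{bend} of $\psi$ is $\psi_\tau(v)-\psi(v)$, where $\psi_\tau$ is the linear extension of $\psi|_\tau$ and $v$ is the marked vector of $\tau'$ outside $\tau$. Concavity means that all bends are nonnegative.

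\textbf{First} we make $\Sigma$ simplicial. Mark the primitive vectors. For $j=n,\ldots,2$, perform the star subdivisions at the sums of the primitive vectors of the $j$-dimensional cones of $\Sigma$, and mark these sums. Let $\phi_j$ be linear on the cones of this stage, with value $1$ at the new vectors and $0$ on all other rays. On a cone of the previous stage which is subdivided at $b$, the function $\phi_j$ is the minimum of the equations of the facets not containing $b$, normalized to be $1$ at $b$.

The resulting marked vectors have moderate norm. By Cramer's rule, the bends of the $\phi_j$ are fractions with moderate numerator and denominator, and each bend is a combination of values at marked vectors with moderate coefficients. If two adjacent cones are first separated at stage $j$, then the bend of $\phi_j$ is positive, and that of $\phi_{j'}$ is zero for $j'>j$. Hence $\psi:=\sum_ja^j\phi_j$ has margin $1$ for a moderate $a$. The largest multiplicity $\mu$ is moderate.

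\textbf{Second} we describe a round which lowers multiplicities. Put $\gamma:=1/(4n)$. In each nonzero cone $\tau$ we choose a lattice vector $b_\tau=\sum\lambda_vv$, where $v$ runs through the marked vectors of $\tau$. If $\tau$ has multiplicity one, all $\lambda_v$ are $1$. Otherwise take an element of prime order $q$ in $N_\tau/\sum\Z v\subseteq(\Q/\Z)^{\dim\tau}$. A given nonzero coordinate is at distance less than $\gamma$ from $0$ for fewer than $2\gamma q$ of its nonzero multiples. As $2n\gamma q\leq q-1$, some nonzero multiple has all its nonzero coordinates in $[\gamma,1-\gamma]$. Let $b_\tau$ be its representative with all $\lambda_v\in(0,1]$. We make the choice for one cone in each orbit of the admissible group and transport it to the others.

The round consists of the star subdivisions at the $b_\tau$ with $\dim\tau=j$, for $j=n,\ldots,2$, followed by marking $b_\tau$ on each old ray $\tau$. The new cones are the faces of the cones spanned by $b_{\tau_1},\ldots,b_{\tau_r}$, where $\tau_1\subset\cdots\subset\tau_r$ and $\dim\tau_j=j$. The multiplicity of such a cone is that of $\tau_r$ times $\prod\lambda_j$, where $\lambda_j$ is the coefficient in $b_{\tau_j}$ of the vector outside $\tau_{j-1}$. Suppose that $\tau_j$ is the first cone of multiplicity greater than one. Then $\lambda_j\neq1$, since otherwise the nonzero class of $b_{\tau_j}$ would come from $\tau_{j-1}$. So $\lambda_j\leq1-\gamma$.

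Thus after at most $1+4n\log\mu$ rounds all multiplicities are one. Each round multiplies the largest norm by at most $n$, so the norms stay moderate.

\textbf{Third} we follow $\psi$ through a round. Suppose it has margin $\delta\leq1$ before the step for some $j\geq2$. No cone contains two of the cones $\tau$ treated in this step. Let $x_v$ be linear on the current cones, with value $1$ at $v$ and $0$ at the other marked vectors. The corresponding function for the new vector $b_\tau$ is
\[
  x_\tau=\min_{v\in\tau}x_v/\lambda_v.
\]
Put $\delta':=\delta/(33n^2)$. We claim that $\psi+(n+1)\delta'\sum_\tau x_\tau$ has margin $\delta'$.

A perturbation of this function by at most $\delta'$ has the form $\psi+\chi+\sum s_\tau x_\tau$. Here $\chi$ is linear on the current cones, $|\chi(v)|\leq\delta'$ at their marked vectors, and $0\leq s_\tau\leq2(n+1)\delta'$. On two adjacent new cones at most two of the $x_\tau$ are nonzero. So there the perturbation agrees with a minimum of functions $\psi+\chi+sx_v+s'x_{v'}$ with $0\leq s,s'\leq8n(n+1)\delta'$. Each of these is concave, because $(1+16n(n+1))\delta'\leq\delta$. This proves the claim. Changing the marks on the old rays divides the margin by at most $4n$.

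Each round therefore divides the margin by at most $(33n^2)^n$, so the inverse of the final margin $\delta$ is moderate. Each step adds at most $\|\cdot\|$ to $\psi$, so its values at the marked vectors stay moderate. Now multiply $\psi$ by $2/\delta$ and round these values up to integers.
\end{proof}

\section{The resolution theorem}

To turn numerical bounds into an embedding, we need the following criterion.

\begin{thm}[Demailly; Musta\c t\u a, Schwede]\label{seshadri}
Let $Y$ be a smooth projective variety of dimension $n$ over an algebraically closed field. Let $L'$ be a divisor with $L'\cdot C\geq\mathrm{mult}_yC$ for all integral curves $C$ and all $y\in C$. Then $K_Y+(2n+1)L'$ is very ample.
\end{thm}

\begin{proof}
By Seshadri's criterion $L'$ is ample, and all Seshadri constants of $(2n+1)L'$ exceed $2n$. Apply \cite[5.1.19]{laz} in characteristic zero and \cite[3.2(iii)]{ms} otherwise.
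\end{proof}

\begin{thm}\label{main}
There is an absolute constant $c$ with the following property. Let $n\geq1$, $d\geq2$ and $\Delta:=d^{2^{cn}}$, and let $k$ be a field of characteristic zero or greater than $\Delta$. Let $X\subseteq\PP^N_k$ be a closed subvariety of dimension $n$ and degree at most $d$, and let $\cI\subseteq\cO_X$ be a nonzero ideal generated by forms of degree $d$. Let $Z$ be the union of the zero set of $\cI$ and the non-smooth locus. Then there are a smooth projective $k$-variety $Y$ and a morphism $\pi:Y\to X$ such that:
\begin{enumerate}
\item $\pi$ is an isomorphism over the dense open subset $X\setminus Z$.
\item $\cI\cO_Y$ is invertible, and $\pi^{-1}(Z)$ is the support of a divisor which has simple normal crossings over $\kb$.
\item There is a divisor $M$ on $Y$ such that $M$ and $M-H$ are very ample, and the degrees of $Y$, $\pi^{-1}(Z)_{\mathrm{red}}$ and $\dv(\cI\cO_Y)$ with respect to $M$ are at most $\Delta$.
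\end{enumerate}
\end{thm}

\begin{proof}
\textbf{First} we dispose of $\cI$. By \ref{support}, the set $Z$ is cut out by forms of degree $B_n\leq2(n+1)d^3$. The blow-up of $\cI$, embedded as a graph by the Segre map, has hyperplane class $H+(dH-\dv\cI)$ and degree at most $(d+1)^nd$. We replace $X$ by this blow-up and take the preimage of $Z$ as $Z_0$. This replaces $d$ by $d^{O(n)}$, which does not change the meaning of ``moderate''. The two divisors in (3) are contained in members of $|B_nH|$ and $|dH|$ for the original $H$, so their degrees are at most $B_nM^n$ and $dM^n$. It is therefore enough to bound $M^n$.

\textbf{Second} we construct $Y$. Apply \ref{fan} with the group $\mathrm{Aut}(\kb/k)$. By \cite[II.2]{kkms}, the subdivision defines a modification $\bar Y\to X'_\kb$ which is an isomorphism over $U$, such that $\bar Y$ is smooth and its boundary has simple normal crossings. Let $E_v$ be the boundary component belonging to a primitive vector $v$, and put $A:=\sum\psi(v)E_v$. Then $\bar Y$ is the blow-up of an ideal $\cJ$ with $\cJ\cO_{\bar Y}=\cO(-A)$; no normalization is needed, because the subdivision is unimodular. Near a point with cone $\sigma$, the ideal $\cJ$ is the sum of the $\cO(-G)$, where $G$ runs through the local Cartier divisors supported on the boundary with $G\geq\psi$ on $\sigma$.

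By \ref{numerical}, the ideals $\cO(-G)$ are defined over the separable closure of $k$. Hence so is $\cJ$, and being Galois invariant, it is defined over $k$. Its blow-up $Y\to X'$ satisfies (1) and (2), and $A$ is defined over $k$. For the rest of the proof we can work over $\kb$.

\textbf{Third} we show that $bL-A$ is nef for a moderate integer $b$. Let $C\subseteq\bar Y$ be an integral curve. Let $\tau$ be the cone of the stratum containing its generic point, and let $\sigma$ be the smallest cone of $\Sigma$ containing $\tau$. One of the linear pieces $\ell$ of $\psi|_\sigma$ agrees with $\psi$ on $\tau$, and $\ell\geq\psi$ on $\sigma$. By \ref{toroidal} and Cramer's rule, $\ell$ is the restriction of a rational combination $G_1$ of at most $n$ divisors $\Theta_{\fa,\fb}$, with moderate coefficients. Let $G_2$ be the sum of the $\Theta_{\fa,\fb}$ which vanish on $\sigma$.

If $E_v$ meets $C$, then $v$ lies in a cone of $\Sigma$ which has $\sigma$ as a face. If $v\in\sigma$, then $G_1(v)\geq\psi(v)$ and $G_2(v)=0$, and $G_1(v)=\psi(v)$ if $E_v\supseteq C$. If $v\notin\sigma$, then $G_2(v)\geq1$ by \ref{toroidal}, while $G_1(v)$ and $\psi(v)$ are moderate. So for a moderate $b'$, the divisor $G_1+b'G_2-A$ is effective near $C$ and does not contain $C$ in its support. Since $|\Theta_{\fa,\fb}\cdot C|\leq L\cdot C$ by \ref{numerical}, we get
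\[
  A\cdot C\leq(G_1+b'G_2)\cdot C\leq b\,L\cdot C
\]
with a moderate $b$ independent of $C$.

\textbf{Finally} put $L':=(b+1)L-A$. If $C$ is not contracted in $X'$, then $L'\cdot C\geq L\cdot C$, and $L|_C$ is globally generated of positive degree. If $C$ is contracted, then $L'\cdot C=-A\cdot C$, and $\cO(-A)|_C$ is globally generated of positive degree. Such a line bundle has a nonzero section vanishing at any given $y\in C$, so $L'\cdot C\geq\mathrm{mult}_yC$ in both cases. By \ref{seshadri}, the divisor
\[
  M:=K_Y+(2n+1)L'+H
\]
is very ample, and so is $M-H$.

The ramification divisor of the generic projection $Y\to\PP^n$ pushes forward to a divisor bounded by the homogeneous discriminant of $P_{n+1}$. So $K_Y\cdot H^{n-1}\leq d^2$. As $A$ is effective, \ref{numerical} shows that $M\cdot H^{n-1}$ is moderate. On each component of $\bar Y$, the Hodge type inequality \cite[1.6.1, 1.6.5]{laz} gives $M^n\,(H^n)^{n-1}\leq(M\cdot H^{n-1})^n$. Hence $M^n$ is moderate.
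\end{proof}

Taking $\cI=\cO_X$, we get a value for the constant in \cite[9.3]{bs}:

\begin{cor}
Let $d\geq2$. Over any field of characteristic $p>d^{2^{cn}}$, every projective variety of dimension at most $n$ and degree at most $d$ has a resolution of singularities which is an isomorphism over its smooth locus. \qed
\end{cor}

By transfer, \cite[9.2]{bs} thus extends to *projective *varieties of finite *dimension and \emph{infinite} *degree $d$, provided the *characteristic is zero or exceeds every finite power of $d$.

\begin{satz}\label{equivariant}
In \ref{main}, let $G\subseteq\mathrm{GL}_{N+1}(k)$ be a group preserving $X$ and $\cI$. Then $\pi$ can be chosen as a composite of normalizations and blow-ups of $G$-stable ideals.
\end{satz}

\begin{proof}
The passage to the blow-up of $\cI$ is equivariant if we use all forms of degree $d$ in $\cI$, and so is the reduction of $N$ in section 2. Let $G$ act linearly on the coefficients of the $\ell_j$ and of $h$, in such a way that these forms are invariant, and trivially on all other indeterminates. This action commutes with the $\sigma$ and the $\delta_{\nu l}$, and the coefficients of the $P_l$ and of $f_n$ are invariant.

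Suppose that the $f_j$ with $j\geq i$ have invariant coefficients. Then so do the $f_{j,s}$ and $f_{j,s,l}$, and their contents are $G$-stable. So each space in $\cP_i$ is stable under the action on coefficients, and its reduced echelon basis is invariant. We can therefore choose the factors $q$ and the test polynomials in \ref{tower}(d) over the fixed field $(K_i')^G$ instead of $K_i'$. This affects no proof, since we only used that the field is infinite, contains the coefficients of the data, and is independent of the $\eta$'s adjoined afterwards. Then $f_{i-1}$ has invariant coefficients.

By induction all $\fc_{i,s}$ are $G$-stable. So $G$ and $\mathrm{Aut}(\kb/k)$ generate an admissible group, and \ref{fan} makes $\cJ$ stable as well.
\end{proof}

\section{Weak factorization}

Let $k$ be algebraically closed. A \emph{weak factorization} of a birational map with respect to an open subset $U$ on which it is an isomorphism is a factorization into blow-ups and blow-downs of smooth complete varieties, with smooth irreducible centres disjoint from $U$. We quote the part of W\l odarczyk's proof which does not depend on the characteristic.

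\begin{thm}[W\l odarczyk]\label{cobordism}
Let $X$ and $Y$ be smooth projective varieties with a common dense open subset $U$. Let $W$ be a smooth projective variety with an action of $\Gm$ whose isotropy groups are reduced. Assume that $W$ contains $U\times\PP^1$, with the standard action on $\PP^1$, as an invariant open subset, and that the closures of $U\times\{0\}$ and $U\times\{\infty\}$ are $X$ and $Y$. Then $X\dashrightarrow Y$ has a weak factorization with respect to $U$.
\end{thm}

\begin{proof}
The variety $W\setminus(X\cup Y)$ is a smooth birational cobordism between $X$ and $Y$. It is trivial over $U$, and it is quasi-projective, hence collapsible. The factorization is derived from such a cobordism in \cite{wlo} by $\pi$-desingularization; see \cite[1.5]{wlo} for a summary. As stated in the introduction of \cite{wlo}, characteristic zero enters only through Hironaka's theorems, which serve to construct the cobordism and to prove an addendum on normal crossings.
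\end{proof}

We can now give a value for the constant in \cite[9.10]{bs}. It does not depend on the open subset.

\begin{cor}
There is an absolute constant $c'$ with the following property. Let $\Phi:X\to Y$ be a birational morphism between smooth $n$-dimensional closed subvarieties of projective spaces over $k$, whose graph has degree at most $d$ in the Segre embedding, where $d\geq2$. If $p>d^{2^{c'n}}$, then $\Phi$ has a weak factorization with respect to the largest open subset $U$ on which it is an isomorphism.
\end{cor}

\begin{proof}
We follow the construction of cobordisms in \cite[2.3]{akmw}. Let $H_Y$ be the hyperplane class of $Y$. The hyperplane sections of $X$ push forward to a linear system of divisors $G$ on $Y$ of degree at most $d$. Its base ideal $\cJ$ is trivial on $U$, and its blow-up is $X$.

Given $y\in Y$, a general projection $\rho:Y\to\PP^n$ is \'etale at $y$, and its fibre through $y$ meets $G$ at most in $y$. Then $\rho^*\rho_*G-G$ is effective and misses $y$. So $dH_Y-G$ is globally generated, and hence so is $\cJ(dH_Y)$.

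Let $W_0$ be the blow-up of $Y\times\PP^1$ in the sum of $\cJ$ and the ideal of $Y\times\{0\}$, and let $E$ be the divisor of this ideal on $W_0$. The strict transform of $Y\times\{0\}$ is $X$, and it has a neighbourhood which is a line bundle over $X$. So $W_0$ is smooth along $X$, along $Y\times\{\infty\}$ and on $U\times\PP^1$. If $H$ is the Segre class of $Y\times\PP^1$, then $(d+1)H-E$ is very ample and $\Gm$-linearized, of degree at most $(d+1)^{n+1}(n+1)d$.

Apply \ref{main} and \ref{equivariant} to $W_0$, the unit ideal and the group $\Gm(k)$. We get a smooth projective variety $W$, isomorphic to $W_0$ over the smooth locus, with a very ample divisor $M$ of moderate degree. Ideals stable under $\Gm(k)$ are stable under $\Gm$, so the action lifts to $W$.

The weights of $\Gm$ on the sections of $M$ lie in an interval whose length is the degree of a general orbit closure. This degree is at most $M\cdot H_Y^n\leq M^{n+1}<p$. So the isotropy groups are reduced, and \ref{cobordism} applies.
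\end{proof}

\end{document}
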